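\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,times,enumerate}

\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\square$\medskip}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\C{\mathcal C}
\def\m{{\mathfrak m}}
\def\a{{\mathfrak a}}
\def\I{{\mathfrak I}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Assumptions}[Theorem]{Assumptions}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\baselineskip=16pt

\title[Monomial curves in $\P^3$]
{Monomial curves in $\P^3$ are set-theoretic complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS 2020 {\em Mathematics Subject Classification}.
Primary 14M10; Secondary 14H50, 14C20, 14M25.}

\begin{abstract}
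We prove that every monomial curve in $\P^3$ over an algebraically closed field of characteristic zero is the intersection of two surfaces, one of which is normal with at most two singular points. This extends to characteristic zero the theorems of Hartshorne, Ferrand, and Moh for these curves. In particular there are smooth rational curves of every degree that are set-theoretic complete intersections.
\end{abstract}

\maketitle

\section{Introduction}

A curve in $\P^3$ is a {\it set-theoretic complete intersection} if it is the zero set of two homogeneous polynomials. It is an old problem whether every connected curve has this property; see \cite{HP2} for its history. The standard test cases are the {\it monomial curves}
$$(s^d:s^{d-a}t^a:s^{d-b}t^b:t^d),\qquad 0<a<b<d,$$
and above all the smooth rational curves $(s^d:s^{d-1}t:st^{d-1}:t^d)$.

In characteristic $p>0$, Hartshorne \cite{H} showed that these smooth curves are set-theoretic complete intersections, and the work of Ferrand \cite{F} and Moh \cite{M} covers all monomial curves. The curve is cut out by one equation on the normalization of a cone, and a Frobenius power of that equation descends to the cone. In characteristic zero the arithmetically Cohen--Macaulay monomial curves were settled by Robbiano and Valla \cite{RV}. For the smooth curves of degree $d\ge4$ the literature consists of restrictions on the two surfaces. Neither can be binomial \cite{T}. For $d=4$ there are further conditions on the equations \cite{HH}, and both must have degree at least five \cite{D}. Hartshorne and Polini \cite{HP}, continuing work of Jaffe and Boraty\'nski, computed the groups of almost Cartier divisors in which the obstruction to descent lies. They deduced that a smooth set-theoretic complete intersection on a surface with ordinary singularities, not contained in the singular locus, has genus at least of the order of $d^{3/2}$.

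In this paper we prove that {\it every monomial curve in $\P^3$ is a set-theoretic complete intersection in characteristic zero} (Theorem \ref{main}). One of the two surfaces can be taken smooth outside two points. Thus no bound of that kind holds on arbitrary normal surfaces.

The idea is to construct a complete intersection in which the curve has very high multiplicity and the residual curve is small, and then to remove the residual curve. In Section 2 we introduce the translates of the curve under the diagonal torus and prove an interpolation lemma. In Section 3 we show how to add components to a complete intersection and how to remove them. In Section 4 we prove that any finite union of translates becomes a set-theoretic complete intersection after adding one prescribed complete intersection. In Section 5 we construct the complete intersection with small residual curve, and in Section 6 we combine these results.

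Our way of adding components uses a determinant identity of the kind introduced by Barile and Terai \cite{B}, \cite{BT}. Our way of removing them generalizes the classical use of symmetric determinants to produce surfaces in contact along a curve, as in \cite{V}. The overall plan is analogous to the addition and subtraction principles for Euler class groups of affine rings \cite{BS}. No results from these papers are used in the proofs.

\section{Translates and interpolation}

\begin{Assumptions}\label{A}
The field $k$ is algebraically closed of characteristic zero. We fix integers $0<a<b<d$ with $\gcd(a,b,d)=1$; all constants may depend on them. The coordinates $x,y,z,w$ of $\P^3$ have {\it weights} $0,a,b,d$. A {\it form} is a homogeneous polynomial, and it is {\it isobaric} if all its monomials have the same weight.
\end{Assumptions}

Let $T=(k^*)^2/\{(\zeta^a,\zeta^b):\zeta^d=1\}$. For $\theta=(\theta_1,\theta_2)\in T$, the closure of
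$$\{(1:\theta_1u^a:\theta_2u^b:u^d)\mid u\in k^*\}$$
is a curve of degree $d$, which we call a {\it translate} and identify with $\theta$. The monomial curve $\C$ is the translate $\theta=1$. The characters of $T$ are the Laurent monomials of degree $0$ and weight $0$. We fix a Laurent monomial $t$ of degree $0$ and weight $1$, which identifies $\{xyzw\neq0\}$ with $k^*\times T$. Each translate meets $\{xyzw=0\}$ in the two points defined by $\a=(y,z,xw)$.

A {\it basic curve} is a translate or the line $L=V(z,w)$. We identify a finite set of basic curves with its union. In the chart $y=1$ the basic curves are smooth and pairwise disjoint. The completion of $k[x,z,w]$ along a basic curve $\gamma$ is
$$R_\gamma=k[t,t^{-1}][[\xi,\eta]]\quad\text{for a translate},\qquad R_L=k[x][[\xi,\eta]].$$
Here $\xi,\eta$ are any local parameters of $T$ at $\gamma$ in the first case, and $(\xi,\eta)=(z,w)$ in the second. We write $\m=(\xi,\eta)$, and we map forms to $R_\gamma$ by setting $y=1$.

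Put $|t^i|=\max\{-i/a,\ i/(d-a)\}$ on a translate and $|x^i|=i$ on $L$. The {\it size} $|h|$ of $h\in R_\gamma$ is the supremum of these numbers over all terms of $h$. We have $|hh'|\le|h|+|h'|$, and $|U^{-1}|\le d\,|U|$ for a unit $U$ of the coefficient ring. Looking at the variables and at the generators of $\a$, we see that a form $F$ satisfies
\begin{equation}\label{size}
|F|\le\deg F-\nu/d\qquad\text{if }F\in\a^\nu,\ \nu\ge0 .
\end{equation}

\begin{Lemma}\label{interp}
For every $r$ there is a constant $c$ with the following property. Let $E$ be a set of at most $r$ basic curves, let $K\ge1$ and $n\ge cK$. For each $\gamma\in E$ let $h_\gamma\in R_\gamma$ be a series whose terms of degree less than $K$ in $\xi,\eta$ have size at most $n-cK$. Then there is a form of degree $n$ that is congruent to $h_\gamma$ modulo $\m^K$ for all $\gamma\in E$.
\end{Lemma}
\demo We look for a polynomial in $x,z,w$ of degree at most $n$. In the chart $y=1$ these variables have weights $-a,\ b-a,\ d-a$, which generate $\Z$ as a monoid. The monomials of weight $0$ are constant on each basic curve, and a fixed finite set of them separates the basic curves. So there is a polynomial $\epsilon_\gamma$, of degree bounded in terms of $r$, equal to $1$ on $\gamma$ and to $0$ on the rest of $E$. Multiplying by $1-(1-\epsilon_\gamma^K)^K$ and adding, we reduce to the case of one curve.

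For $L$ we simply truncate the series. For a translate, the truncated series is a finite sum $\sum t^ih_i$ with $h_i\in k[[\xi,\eta]]$. A power of $x$ or $w$, times a monomial of bounded degree, gives a monomial of weight $i$ and degree at most $|t^i|+O(1)$. This monomial is $t^i$ times a character. Finally the characters $x^{d-a}w^a$ and $x^{b-a}z^a$ are \'etale coordinates on $T$, so every element of $k[[\xi,\eta]]$ is congruent modulo $\m^K$ to a polynomial of degree less than $K$ in them. \QED

\begin{Definition}
A form is a {\it unit on $\gamma$} if it is a unit of $R_\gamma$. It is {\it pure} on a set $E$ of basic curves if on each of them it is a unit or vanishes identically. A form $P$ {\it has a direction} along a translate if $P\equiv U\xi \pmod{\m^2}$, for a unit $U$ of $k[t,t^{-1}]$ and a local parameter $\xi$ of $T$. The direction is the line spanned by $\xi$ in the cotangent space of $T$.

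A {\it pair} $(P,G)$ consists of two forms whose zero set $V(P,G)$, called the {\it support}, is a finite nonempty union of basic curves, and such that $P$ has a direction along each translate in the support. The directions of the pair are those of $P$. Its {\it multiplicities} are those of the complete intersection scheme along its components.
\end{Definition}

An isobaric form is pure on all translates. It has a direction along each translate on which it vanishes to order exactly one.

\begin{Lemma}\label{move}
Let $(P,G)$ be a pair with $G\in\a$, and let $P$ be pure on a finite set $E\supset V(P,G)$. For every large $n$ there is a form $P'=G^n+HP$ such that $H$ is a unit on the curves of $V(P,G)$ and $P'$ is a unit on the other curves of $E$. Then $(P',P)$ is a pair with the same support and directions as $(P,G)$, and with $n$ times its multiplicities.
\end{Lemma}
\demo Prescribe $H\equiv1\pmod\m$ where $P$ vanishes and $H\equiv(1-G^n)/P\pmod\m$ where $P$ is a unit. By (\ref{size}) these values have size at most $n\deg G-n/d+d\deg P$, so Lemma \ref{interp} applies for large $n$. If $P$ vanishes on a curve of $E$ outside the support, then $G$ is a unit there, because basic curves are disjoint in our chart. The last assertion is clear for $n\ge2$. \QED

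\begin{Remark}\label{uniform}
The bound for $n$ depends only on the degrees and on an upper bound for the number of curves. It does not depend on the positions of the curves. The same will be true of every bound in Section 3. We agree to choose all exponents as functions of such numerical data. Then the degrees and multiplicities produced by each construction depend only on the degrees, multiplicities, and bounds on the number of curves that go into it.
\end{Remark}

\section{Adding and removing components}

\begin{Definition}\label{fit}
A pair $(B,A)$ with support $D$ {\it fits} a pair $(P,G)$ if $D\subset V(P,G)$ and the following hold.
\begin{enumerate}[(a)]
\item The ratio of the multiplicities of the two pairs is the same along all curves of $D$.
\item For each $\gamma\in D$ there are $q,j\ge1$ and a choice of $\xi,\eta$ such that $(P,G)=(P,B^j)$ in $R_\gamma$, and such that, when $\xi$ and $\eta$ are given {\it orders} $2$ and $2q+1$, the initial forms of $P$ and $B$ are $U\xi^q$ and $U'\eta$. Here $U,U'$ are units of the coefficient ring.
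\end{enumerate}
We say $P$ has {\it slope at most $\rho$} along $\gamma$ if each term of order $2q+i$ in $P/U$ has size at most $\rho i$. The slope of $B$ is defined in the same way from $B/U'$, with $2q+1$ in place of $2q$.
\end{Definition}

In this situation $R_\gamma/(B)$ is a power series ring in $\xi$, in which $P$ is a unit times $\xi^q$. Hence $\m^q\subset(P,B)$, and $(P,G)$ has multiplicity $qj$. In $R_\gamma/(B)$ the element $A$ divides a power of $\xi$, so it is a unit times a power of $\xi$. Thus, if the two pairs have equal multiplicities along $\gamma$, then
\begin{equation}\label{ideals}
(P,G)=(P,B^j)\quad\text{and}\quad(B,A)=(B,P^j)\qquad\text{in }R_\gamma .
\end{equation}

\begin{Lemma}\label{keep}
Condition {\rm(b)} holds along any translate where $P$ and $B$ have different directions. The relation of fitting is preserved when $G$ or $A$ is replaced by a power, and when Lemma \ref{move} is applied to either pair with $n$ large.
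\end{Lemma}
\demo For the first statement take $q=1$, and take $\xi,\eta$ in the two directions. Then $R_\gamma/(P)$ is a power series ring in $B$, in which $G$ divides a power of $B$. The statement about powers is clear. Now let $n\ge2q$. Neither application of Lemma \ref{move} changes an initial form except by a unit. If $B'=A^n+HB$, then $A^n\in(P,B^2)$, so $B'$ is a unit times $B$ modulo $P$. If $P'=G^n+HP$, write $G=QB^j+hP$ with $Q$ a unit. Then $P'=Q^nB^{jn}+(\text{unit})P$, so $(P',P)=(P',B^{jn})$. \QED

The next proposition removes a small complete intersection from a large one.

\begin{Proposition}\label{remove}
For every $\rho\ge1$ there is $\delta>0$ with the following property. Let $(B,A)$ be a pair with support $D$ that fits $(P,G)$ with equal multiplicities. Let $E\supset V(P,G)$ be a set of at most $\rho$ basic curves. Assume that
\begin{enumerate}[{\rm(i)}]
\item $P$ is pure on $E$, and $B$ is a unit on the curves of $E\setminus D$;
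\item $\deg A,\deg B\le\rho$, and $P$ has slope at most $\rho$ along $D$;
\item $|P|\le(1-1/\rho)\deg P$ and $|G|\le(1-1/\rho)\deg G$ on every curve of $E$;
\item there are integers $\kappa\ge1/\delta$ and $2\le N\le\delta\deg P$ with
$$\kappa\,(\deg P+N\deg A)=N\deg G+\deg B .$$
\end{enumerate}
Then there is a pair $(F,\Gamma)$ whose support consists of the curves of $V(P,G)$ not in $D$, with $F$ pure on $E$. Its directions are those of $(P,G)$, and its multiplicities are proportional to those of $(P,G)$.
\end{Proposition}
\demo Let $e=\deg P$, let $n$ be the common value in (iv), and put
$$F_0=P^\kappa A^{\kappa N}-BG^N .$$
This is a form of degree $n$. For small $\delta$ we have $e\le\delta n$ and $\kappa N\le\delta n$, while $\kappa e$ and $N\deg G$ are at least $n/2$. So (iii) gives $|F_0|\le n-n/(2\rho)$ on $E$. We will take $F=F_0-PBH$ for a suitable form $H$. The letter $c$ denotes constants depending only on $\rho$.

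Let $\gamma\in D$ and put $\omega=jN+1$. Note that $qj\le\rho^2$. By (\ref{ideals}), $F_0$ is a unit times $P^{\kappa\omega}$ modulo $B$, and a unit times $B^\omega$ modulo $P$. The elements
$$\xi^h(P/U)^i(B/U')^l,\qquad 0\le h<q,\quad i,l\ge0,$$
have as initial forms all the monomials in $\xi,\eta$, each exactly once. So $F_0$ has a unique expansion in these elements, with coefficients in the coefficient ring. Both $P$ and $B$ have slope at most $c$. By induction on the order, the coefficient of an element of order $v$ has size at most $|F_0|+cv$. Let $PBH_\gamma$ be the sum of the terms with $i,l\ge1$. The terms with $l=0$ depend only on $F_0$ modulo $B$, and those with $i=0$ only on $F_0$ modulo $P$. Therefore
\begin{equation}\label{binom}
F_0-PBH_\gamma=uP^{\kappa\omega}+u'B^\omega,\qquad u,u'\in R_\gamma^* .
\end{equation}
Choose $K\le c\kappa N$ such that $\m^{K-1}\subset(P^{\kappa\omega},B^\omega)$ for all $\gamma\in D$. Then (\ref{binom}) remains true, with other units, if $H_\gamma$ is changed modulo $\m^K$.

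On the other curves of $E$ put $H_\gamma=1$ if $P$ vanishes, and let $H_\gamma$ be the value of $F_0/PB$ modulo $\m$ if $P$ is a unit. In every case the terms of $H_\gamma$ of degree less than $K$ have size at most
$$|F_0|+ce+cK\le n-n/(2\rho)+c\delta n .$$
For small $\delta$, Lemma \ref{interp} gives a form $H$ of degree $n-e-\deg B$ congruent to each $H_\gamma$ modulo $\m^K$. Put $F=F_0-PBH$. Then $F$ vanishes on every curve of $E$, except those where $P=0$ and $G$ is a unit, and on those $F$ is a unit. Along $V(P,G)\setminus D$ we have $F\equiv-BP\pmod{\m^2}$, so $F$ has the direction of $P$.

The forms $P$ and $B$ are coprime: a common factor would vanish on a curve of $V(P,G)$, contrary to (i) or to Definition \ref{fit}(b). So $(F,B)$ is a complete intersection with zero set $V(P,B)$. Let $m$ be the product of the integers $\omega$. We claim that $P^{\kappa m}\in(F,B^m)$. This ideal is unmixed, so it is enough to look at the generic points of $V(P,B)$. Along $D$, (\ref{binom}) shows that $P^{\kappa m}$ is a unit times $B^m$ modulo $F$. Along any other component both $A$ and $G$ are invertible, and the same conclusion follows from
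$$P^\kappa A^{\kappa N}\equiv B\,(G^N+PH)\pmod F .$$
Thus $P^{\kappa m}\equiv B^m\Gamma\pmod F$ for a form $\Gamma$ that vanishes on no component of $V(P,B)$. Now $V(F,\Gamma)$ lies in $V(F,P)=V(P,BG)$, so it has pure dimension one. Where $B$ is invertible we have $(F,\Gamma)=(F,P^{\kappa m})$. Hence the components of $V(F,\Gamma)$ are the curves of $V(P,G)\setminus D$, with multiplicities multiplied by $\kappa mN$. \QED

We can always meet these numerical conditions by first adding another curve with very high multiplicity.

\begin{Proposition}\label{exchange}
Let $(P_0,G_0)$ be a pair whose support $W$ contains a translate. Let $(g,f)$ be a pair whose support $\Theta$ consists of translates not in $W$. Let $D$ be either empty or the support of a pair $(B,A)$ that fits $(P_0,G_0)$, with $A\in\a$. Suppose $P_0,g,B$ are pure on a finite set $E\supset W\cup\Theta$.

Then there is a pair with support $(W\setminus D)\cup\Theta$ whose first form is pure on $E$. Along $W\setminus D$ it has the directions of $(P_0,G_0)$ and proportional multiplicities. Along $\Theta$ it has the directions of $(g,f)$ and proportional multiplicities.
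\end{Proposition}
\demo By Lemma \ref{move} we may assume that $g$ is a unit on $E\setminus\Theta$. As in the proof of that lemma, there is a form $\phi_0=f^m+gH_0$ vanishing on $E\setminus\Theta$. By Lemma \ref{interp} there is a form $\psi$ that vanishes on $E\setminus\Theta$ and is a unit on $\Theta$. Put $n_0=2\deg g\deg\phi_0$. By Lemmas \ref{move} and \ref{keep} we may assume that $P_0$ is a unit on $E\setminus W$, that $B$ is a unit on $E\setminus D$, that the two pairs have equal multiplicities along $D$, and that $n_0$ divides $e_1=\deg P_0$, $e_2=\deg G_0$, and $\deg B$.

Let $M=i\deg g$ be a large multiple of $n_0$, and consider the form
$$\phi=\phi_0^{\,i_1}+g\,y^{i_2}\psi^{i_3}\qquad(0\le i_2<\deg\psi)$$
of degree $(M+e_1+e_2)/2$. Here $i,i_1,i_3\ge\epsilon M$ with $\epsilon>0$ independent of $M$. Both $\phi_0^{\,i_1-1}$ and $\psi^{i_3}$ lie in $(P_0,G_0)$ as soon as the exponents exceed $e_1e_2$. So $\phi=P_0G^*-G_0P^*$ with $P^*,G^*$ vanishing on $\Theta$. Add to $(P^*,G^*)$ the vector $(P_0,G_0)$ times a power of $y$, so that $P^*$ becomes a unit on $\Theta$. Now put
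$$P=g^iP_0+\phi P^*,\qquad G=g^iG_0+\phi G^* .$$
These forms have degrees $M+e_1$ and $M+e_2$, and $P_0G-G_0P=\phi^2$. It follows that $V(P,G)=W\cup V(g,\phi)=W\cup\Theta$.

Along $\Theta$, the form $P$ is a unit times $g$ modulo $\m^2$, and $(P,G)=(P,\phi^2)$ has $2ii_1m$ times the multiplicity of $(g,f)$. Along $E\setminus\Theta$, the forms $P,G$ agree with $g^iP_0,\ g^iG_0$ modulo $\m^{\lceil\epsilon M\rceil}$. So $P$ is pure on $E$. By Nakayama's lemma, for large $M$ the pair $(P,G)$ generates the same ideal as $(P_0,G_0)$ along $W$, it has the same directions, and $(B,A)$ fits it. If $D$ is empty we are done.

Otherwise we check the hypotheses of Proposition \ref{remove} with $\rho$ independent of $M$. Since $g,\phi_0,\psi\in\a$, condition (iii) follows from (\ref{size}). Along $D$ the slope of $g^iP_0$ is bounded independently of $i$, because sizes are subadditive. The remaining terms of $P/U$ have order at least $2\epsilon M$ and size at most $(d+1)(M+e_1)$. This gives (ii). Finally let $\kappa$ be a large multiple of $n_0$ and put
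$$N=\kappa+1,\qquad M=\kappa\,(e_1+N\deg A)-Ne_2-\deg B .$$
Then $n_0$ divides $M$, the equation in (iv) holds, and $N/M\to0$ as $\kappa\to\infty$. \QED

\section{Complete intersections of translates}

We will need to recognize forms on binomial surfaces. Let $\chi,\tau$ be a basis of the character group of $T$, and let $S$ be the closure of $\{\chi=\text{constant}\}$. It is an integral surface defined by a binomial $\Phi$, and the translates on $S$ are parametrized by $\tau\in k^*$. The {\it boundary curves} of $S$ are its curves in $\{xyzw=0\}$. A {\it branch} is a prime divisor of the normalization lying over a boundary curve.

\begin{Lemma}\label{toric}
\begin{enumerate}[{\rm(a)}]
\item The function $\tau$ has a zero or a pole on every branch.
\item There is $K_\chi\ge1$, depending only on $\chi$, such that a rational function vanishing to order at least $K_\chi$ on all branches over a boundary curve lies in the maximal ideal of the local ring of $S$ along that curve.
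\item A rational section of $\mathcal O_S(n)$ that is regular at the generic point of every curve is the restriction of a form.
\end{enumerate}
\end{Lemma}
\demo If $v$ is a valuation with $v(\chi)=v(\tau)=0$, then its values on $y/x,z/x,w/x$ are $av(t),bv(t),dv(t)$. So its center either meets $\{xyzw\ne0\}$ or is a point. This proves (a). For (b) use the conductor, and note that the surfaces with the same $\chi$ are projectively equivalent. Part (c) holds because $k[x,y,z,w]/(\Phi)$ satisfies $S_2$. \QED

For $c\in k^*$ we call $y^d-cx^{d-a}w^a$ a {\it $y$-cone} and $z^d-cx^{d-b}w^b$ a {\it $z$-cone}. Each translate lies on one cone of each kind. Their directions are different, and we call them the {\it $y$-direction} and the {\it $z$-direction}. A product of distinct $y$-cones and a product of distinct $z$-cones meet in a reduced union of translates, which we call a {\it grid}.

\begin{Definition}
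A {\it block} is a pair $(g,f)$ of isobaric forms, supported on translates and with all multiplicities one, in which $g$ is a $y$-cone or a $z$-cone.

Let $Z\subset T$ be finite and nonempty, and let $(g,f)$ be a block whose support $\Theta\subset T$ is disjoint from $Z$. A {\it model} of $Z$ relative to this block is a pair with support $Z\cup\Theta$, whose multiplicities are constant on $Z$ and constant on $\Theta$, and which has the direction of $g$ along $\Theta$.

We say $Z$ is {\it good} if, for every such block, every finite $E\subset T$, and either one of the two cone directions, there is a model whose first form is pure on $E$ and whose direction along each curve of $Z$ differs from the chosen one.
\end{Definition}

\begin{Lemma}\label{grid}
Let $Z_1,\dots,Z_m$ be disjoint good subsets of a grid $O$, and let their complement $Z$ in $O$ be nonempty. Then $Z$ has models, relative to any block and pure on any $E$, with the $y$-direction along $Z$, and also models with the $z$-direction. In particular $Z$ is good. Consequently disjoint unions of good sets are good, and if $Z'\subsetneq Z''$ are good then so is $Z''\setminus Z'$.
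\end{Lemma}
\demo We treat the $y$-direction; for the other one exchange the two kinds of cones. Write $O=V(P_0,G_0)$, with $P_0$ the product of the $y$-cones. Choose a general $y$-cone $f'$ and general $z$-cones $g_1,\dots,g_m,g_1',\dots,g_m'$. Put $\Theta_i=V(g_i,P_0)$ and $\Theta_i'=V(g_i',f')$. Enlarge $E$ to contain all these curves, $O$, and the support of the given block.

Take a model $(B_i,A_i)$ of $Z_i$ relative to $(g_i,P_0)$, pure on $E$ and avoiding the $y$-direction. For suitable positive exponents, the pair
$$\bigl(P_0,\ G_0^{\,n_0}g_1^{n_1}\cdots g_m^{n_m}\bigr)$$
has multiplicities proportional to those of $(B_i,A_i)$ on $Z_i\cup\Theta_i$, for every $i$. It has the $y$-direction everywhere, so each $(B_i,A_i)$ fits it by Lemma \ref{keep}. Apply Proposition \ref{exchange} for $i=1,\dots,m$ in turn, removing $Z_i\cup\Theta_i$ and adding the block $(g_i',f')$. We obtain a pair supported on $Z\cup\bigcup\Theta_i'$, with the $z$-direction and a constant multiplicity $n_i'$ along each $\Theta_i'$. The pair $(f',\prod (g_i')^{n_i'})$ fits it. One more application removes $\bigcup\Theta_i'$ and adds the given block.

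For the last statement choose a large grid $O$. A disjoint union is the complement of its complement, and $Z''\setminus Z'$ is the complement of $(O\setminus Z'')\cup Z'$. \QED

Next we exhibit some good sets. Put $\chi_0=y^{d-b}w^{b-a}/z^{d-a}$. We consider primitive characters $\chi$ of three types. For each we fix a character $\tau$ completing it to a basis, an integer $n_\chi$, and a finite set $J_\chi$, as follows.
\begin{enumerate}[(I)]
\item $\chi$ does not involve $z$. The exponent of $z$ in $\tau$ is negative, $n_\chi=1$, and $J_\chi=\{1,\dots,K_\chi\}$.
\item $\chi$ does not involve $y$. The exponent of $y$ in $\tau$ is negative, $n_\chi=1$, and $J_\chi=\{1,\dots,K_\chi\}$.
\item $\chi=y^pz^q/x^rw^u$ with $p,q>0$, and hence $r,u>0$. Modulo $\chi$ we have $\chi_0=\tau^{n_\chi}$ with $n_\chi>0$, and $J_\chi=\{\pm1,\dots,\pm K_\chi\}$.
\end{enumerate}
A finite nonempty subset $Z$ of a coset of $\ker\chi$ is {\it special} if
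\begin{equation}\label{special}
n_\chi\ \text{ divides }\ \#Z\qquad\text{and}\qquad\sum_{\theta\in Z}\tau(\theta)^{-j}=0\quad\text{for all }j\in J_\chi .
\end{equation}
Let $\varphi(\tau)=\prod_{\theta\in Z}(1-\tau/\tau(\theta))$. By Newton's identities, the second condition says that the $K_\chi$ coefficients of $\varphi$ next to the constant term vanish, and in type (III) also the $K_\chi$ coefficients next to the leading term.

\begin{Lemma}\label{specialgood}
Special sets are good.
\end{Lemma}
\demo Let $S=V(\Phi)$ be the binomial surface of the coset containing $Z$.

In type (I) the boundary curves are $V(x,y)$, $V(y,w)$, and the section by $z=0$. On $S$ the function $\chi_0$ is a constant times a positive power of $\tau$, so $\tau$ vanishes along the two lines. Let $-h$ be the exponent of $z$ in $\tau^{\#Z}$. By Lemma \ref{toric}, $z^h\varphi(\tau)$ is the restriction of an isobaric form $G_0$, and $G_0$ vanishes on no boundary curve. So $\Phi$ and $G_0$ define $Z$ with its reduced structure, and their directions differ. Apply Proposition \ref{exchange} with $D=\emptyset$ to $(\Phi,G_0)$ to avoid the $z$-direction, and to $(G_0,\Phi)$ to avoid the $y$-direction. In type (II), reversing the order of the variables shows that $Z$ is again a reduced complete intersection of isobaric forms, and we conclude in the same way.

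In type (III) the boundary curves are $V(x,y)$, $V(y,w)$, $V(x,z)$, and $L$. The function $\chi_0$, and so $\tau$, vanishes along the first two and has a pole along the third. It also has a pole along $L$. Indeed the orders of $z$ and $w$ there are proportional to $u$ and $q$, and $du=ap+bq$ gives $u(d-a)>q(b-a)$. Write $\#Z=n_\chi m$ and $j=(b-a)m$, and consider $G_0=z^{(d-a)m}\varphi(\tau)$. By Lemma \ref{toric}(b) it is invertible along the first two lines, and it is a unit times $y^{(d-b)m}w^j$ along the last two. So it comes from a form, and $(\Phi,G_0)$ is a pair with support $Z\cup L$. Along $Z$ it has multiplicity one and a direction that is neither cone direction. On $S\cap\{y=1\}$ the function $G_0/w^j$ is regular and vanishes only on $Z$. Hence $(\Phi,G_0)=(\Phi,w^j)$ in $R_L$, and the pair $(w,z^{qj})$ fits $(\Phi,G_0)$. Now remove $L$ by Proposition \ref{exchange}. \QED

For each $\chi$ and each $\theta\in T$ there is a set $\theta^*$ such that $\{\theta\}\sqcup\theta^*$ is special for $\chi$. We can choose $\theta^*$ to avoid any given finite set, with cardinality depending only on $\chi$. To see this, take a multiple $n\ge2K_\chi+4$ of $n_\chi$, and use the roots of a general linear combination of $\tau^n-\tau(\theta)^n$ and $\tau^{K_\chi+1}(\tau-\tau(\theta))$.

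We regard finite subsets of $T$ as elements of the group ring $\Z[T]$.

\begin{Lemma}\label{unit}
The special sets generate $\Z[T]$ as an abelian group.
\end{Lemma}
\demo Translating a special set gives a special set, so they generate an ideal $\I$. Fix $\chi$. Modulo sets that are special for $\chi$ we can replace $-[\theta]$ by $\theta^*$, and $[\theta]$ by the union of the sets $\sigma^*$ for $\sigma\in\theta^*$. Choosing all these sets disjoint, we see that every element of $\Z[\ker\chi]$ is congruent to a set. Therefore every element of $\Z[\ker\chi]$ whose degree and power sums satisfy (\ref{special}) lies in $\I$. Note that each power sum is a ring homomorphism $\Z[\ker\chi]\to k$.

Suppose $\I$ is a proper ideal, and let $\pi$ be a homomorphism from $\Z[T]/\I$ to a field. Take $\chi$ of type (I). For a prime number $\ell$, Newton's identities give $\zeta\in\Z[\ker\chi]$ with power sums $1/\ell$ for all $j\in J_\chi$. Then $\ell\zeta-1\in\I$. So the field has characteristic zero.

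Next let $\lambda=(1,2)\in\ker\chi$. The numbers $\tau(\lambda)^{-j}$ for $j\in J_\chi$ are positive powers of $2$, and $\prod_j([\lambda]-\tau(\lambda)^{-j})$ lies in $\I$. Hence $\pi[(1,2)]=2^{i_2}$ for some integer $i_2>0$. In the same way type (II) gives $\pi[(2,1)]=2^{i_1}$ with $i_1>0$.

Now put $\lambda=(2^{i_2},2^{-i_1})$, so that $\pi[\lambda]=1$. This element has infinite order and lies in the kernel of the character $\chi$ of type (III) with $p:q=i_1:i_2$. So $\tau(\lambda)=2^m$ with $m\neq0$. A nonzero integer multiple of $\prod_{j\in J_\chi}([\lambda]-2^{-mj})$ lies in $\I$. Applying $\pi$ gives a contradiction, since $0\notin J_\chi$. \QED

\begin{Theorem}\label{models}
Let $Z\subset T$ be finite and nonempty. Relative to any block with support disjoint from $Z$, and for any finite $E\subset T$, there is a model of $Z$ with the $y$-direction along $Z$ and with first form pure on $E$. It can be chosen so that its degrees and its two multiplicities depend only on $\#Z$, $\#E$, and the degrees of the block.
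\end{Theorem}
\demo By Lemma \ref{unit} we can fix, once and for all, an expression for $1\in\Z[T]$ in terms of special sets. Multiplying it by $Z$ gives
$$Z+\sum Z_i=\sum Z_j'$$
with all $Z_i$ and $Z_j'$ special. Match the occurrences of points on the two sides. For each matched occurrence of a point $\theta$ choose a set $\theta^*$ of type (I), so that these sets are disjoint from each other and from all sets in the relation. For a set $W$ in the relation let $W^*$ be the union of the $\theta^*$ attached to its points.

By Lemmas \ref{grid} and \ref{specialgood} the set $W\sqcup W^*$ is good, so $W$ is good if and only if $W^*$ is. Thus all $Z_i^*$ and $Z_j'^*$ are good. Since
$$Z^*\sqcup\bigsqcup Z_i^*=\bigsqcup Z_j'^*,$$
the set $Z^*$ is good, and so is $Z$. Taking the complement twice in a grid gives a model with the $y$-direction.

This argument uses Lemmas \ref{grid} and \ref{specialgood} in a pattern that depends only on $\#Z$. The same is true of the characters and of the cardinalities of all the sets, provided that we enclose a set of $r$ points in a grid with exactly $r+1$ cones of each kind. The last assertion now follows from Remark \ref{uniform}. \QED

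\section{A complete intersection with small residual curve}

The characters $y^s/x^rz^qw^u$ with all four exponents positive are the lattice points of a nonempty open cone. So we can fix a basis $\chi_1,\chi_2$ consisting of such characters. A {\it level surface} is the closure of $\{\chi_i=\text{constant}\}$ for $i=1$ or $2$; we write $s_i$ for its degree. Its boundary curves are the three lines of $V(y,xzw)$. Two distinct level surfaces have no translate in common if they belong to the same $\chi_i$. Otherwise they have exactly one, and they are transversal along it.

We call a form of degree $e=dn$ {\it admissible} if it is isobaric of weight $be$ and vanishes on none of the three lines. An example is $z^e-x^{(d-b)n}w^{bn}$.

\begin{Lemma}\label{glue}
Let $S$ be a level surface of degree $s$, and let $\Pi$ be a product of equations of distinct level surfaces other than $S$. There is $r_0$, depending only on a bound for $\deg\Pi$, with the following property. Let $P$ be admissible of degree $dn$. Let $\Delta$ be an effective sum of translates on $S$ with $sn-\mu r$ terms, where $\mu\ge1$ and $r\ge r_0$. Suppose that a translate in $S\cap V(\Pi)$ occurs in $\Delta$ if and only if $P$ vanishes on it. Then there is an admissible $P'\equiv P\pmod\Pi$ that cuts out $\Delta+\mu Z$ on $S$, where $Z$ consists of $r$ distinct translates avoiding any given finite set.
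\end{Lemma}
\demo Let $\chi$ be the character of $S$ and $\tau$ the other element of the basis, and put $K=K_\chi+s\deg\Pi$. By B\'ezout's theorem $P/z^{dn}$ restricts on $S$ to $\tau^l\varphi_0(\tau)$, where $\varphi_0$ is a polynomial of degree $sn$ with $\varphi_0(0)\ne0$. Let $\psi(\tau)$ be a polynomial with divisor $\Delta$. We look for $Q(\tau)$ of degree $r$ such that $\varphi=\psi Q^\mu$ satisfies the following: $\varphi/\varphi_0-1$ vanishes to order $K$ at $0$ and at $\infty$, and $\varphi=\varphi_0$ at the translates in $S\cap V(\Pi)$.

After extracting $\mu$-th roots, it is enough to prescribe the first $K$ and the last $K$ coefficients of $Q$, and nonzero values at no more than $\deg\Pi$ points. For $r\ge2K+\deg\Pi$ the solutions form an affine space of positive dimension with no common zero in $k^*$. So a general solution has simple roots avoiding the given set.

On $S$ the rational section $(P/\Pi)(\varphi/\varphi_0-1)$ is regular where $xyzw\ne0$, and it vanishes to order at least $K_\chi$ on every branch. By Lemma \ref{toric} it comes from an isobaric form $H$. Take $P'=P+\Pi H$. \QED

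\begin{Proposition}\label{big}
There are positive integers $r_1,r_2,r$, with $s_1$ dividing $r_1$, such that the following holds for all $\mu_1,\mu_2\ge2$ and all sufficiently large $n$. Put
$$r_3=\mu_1r+\mu_2s_1,\qquad m_1=s_1n-r_1,\qquad m_2=s_2n-r_2,\qquad m_3=s_1n-r_3 .$$
There is a pair $(P,G)$ of isobaric forms with intersection cycle
$$m_1m_2m_3\,\C+\mu_1Z+\mu_2\Theta .$$
Here $Z$ consists of $r_1r_2r$ translates, $\Theta$ is the support of a block $(g,P_3)$ with $g$ a $z$-cone and $\deg P_3=r_1r_2s_1$, and the subsets $\{\C\},Z,\Theta$ of $T$ are disjoint. Along these curves $P$ has the direction of the level surfaces of $\chi_1$, and $|P|\le(1-1/d)\deg P$ and $|G|=0$. Finally
\begin{equation}\label{degG}
\deg P=dn,\qquad\deg G=m_1(s_2m_3-s_1r_2)+s_1r_2r_3 .
\end{equation}
\end{Proposition}
\demo Start with any admissible form of degree $dn$. We apply Lemma \ref{glue} to one surface after another, taking for $\Pi$ the product of the equations of the surfaces already treated. There are three stages. The integers $r_1,r_2,r$ are chosen in this order, each large enough for the number of surfaces present by the end of its stage. They do not depend on $n,\mu_1,\mu_2$.

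First take the surface $\chi_1=1$, with equation $P_1$. On it we arrange the divisor $m_1\C+Z_1$, with $\#Z_1=r_1$ and $\C\notin Z_1$.

Next, for each $\theta\in Z_1$ take the level surface of $\chi_2$ through $\theta$. On it we arrange the divisor $m_2\theta$ plus $r_2$ new translates. Let $P_2$ be the product of the equations of these surfaces, and $Z_2$ the set of all new translates. We choose them so that $\chi_1$ is injective on $Z_2$ and never takes the value $1$.

Finally, for each $\theta\in Z_2$ take the level surface $S$ of $\chi_1$ through $\theta$. Let $P_3$ be the product of their equations. Choose a general $z$-cone $g$, so that $\Theta=V(g,P_3)$ has no translate in $V(P_2)$. On $S$ we arrange the divisor $m_3\theta+\mu_2(\Theta\cap S)$ plus $\mu_1$ times $r$ new translates, avoiding $\Theta$ and $V(P_2)$. The lemma applies because $\theta$ is the only translate of $S\cap V(\Pi)$ on which our form vanishes. Let $Z$ be the set of all these new translates.

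The resulting form $P$ meets $P_1,P_2,P_3$ in the cycles
$$m_1\C+Z_1,\qquad m_2Z_1+Z_2,\qquad m_3Z_2+\mu_1Z+\mu_2\Theta .$$
Put $h=\deg P_1P_2P_3$. For large $n$ the expression $z^{dn}y^{-h}\chi_0^h$ is a monomial. Add to $P$ a general scalar multiple of this monomial times $P_1P_2P_3$. This does not change the three cycles, and $P$ now vanishes to order one along $\C\cup Z\cup\Theta$. Its direction there is that of the level surface, since $m_1,\mu_1,\mu_2\ge2$.

The surface $V(P)$ is smooth at the generic points of $Z_1$ and $Z_2$, because each of these curves occurs in one of the cycles with multiplicity one. Comparing orders of vanishing there, and using unmixedness, we find an isobaric form $G$ with
$$P_1^{m_2m_3}P_3\equiv P_2^{m_3}G\pmod P .$$
It meets $P$ in the required cycle. The weights of $P$ and $G$ are $b\deg P$ and $a\deg G$, which gives the statements about sizes. Lastly $\deg G=s_1m_2m_3-r_1s_2m_3+r_1r_2s_1$. This becomes (\ref{degG}) on using $s_1m_2-r_1s_2=s_2m_1-s_1r_2$ and $m_3-r_1=m_1-r_3$. \QED

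\section{The main theorem and applications}

\begin{Theorem}\label{main}
Let $\C$ be a monomial curve in $\P^3$ over an algebraically closed field of characteristic zero. Then there are surfaces $X$ and $Y$ with $\C=X\cap Y$ as sets. One can choose $X$ smooth outside the points $(1:0:0:0)$ and $(0:0:0:1)$, and hence normal.
\end{Theorem}
\demo Dividing the exponents by their greatest common divisor, we may adopt Assumptions \ref{A}. Take $r_1,r_2,r$ from Proposition \ref{big} and put $e_0=dr_1/s_1$, a multiple of $d$.

Consider any set $Z$ of $r_1r_2r$ translates and any block $(g,P_3)$ with $g$ a $z$-cone and $\deg P_3=r_1r_2s_1$, such that $\{\C\}$, $Z$, and the support $\Theta$ of the block are disjoint. Put $E=\{\C\}\cup Z\cup\Theta$. Theorem \ref{models} followed by Lemma \ref{move} gives a model $(B,A)$ of $Z$ with the following properties. It has the $y$-direction along $Z$ and the $z$-direction along $\Theta$. The form $B$ is a unit on $\C$. The multiplicities $\mu_1$ along $Z$ and $\mu_2$ along $\Theta$ are at least $2$, and $e_0$ divides $\beta=\deg B$. Moreover {\it the numbers $\mu_1,\mu_2,\beta$ and $\alpha=\deg A$ do not depend on $Z$ or on the block}.

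We use these values of $\mu_1,\mu_2$ in Proposition \ref{big}. For every large $e=dn$ we get $(P,G)$, $Z$, $\Theta$, and then a model $(B,A)$ for this particular $Z$ and $\Theta$. By Lemma \ref{keep} it fits $(P,G)$, with equal multiplicities. Since $P$ is isobaric, it is pure on $E$ and has slope $0$. So conditions (i)--(iii) of Proposition \ref{remove} hold with $\rho$ independent of $e$. Let $\delta$ be the corresponding constant. It remains to choose $e$ so that (iv) can be solved.

Fix a prime $\ell>1+1/\delta$ not dividing $\alpha d s_2r_2$. For a large multiple $N$ of $d$ put
$$\sigma=e_0+N\alpha,\qquad e=e_0+(\ell-1)\sigma .$$
Then $d$ divides $e$, and
$$N\le\delta e,\qquad e+N\alpha=\ell\sigma,\qquad m_1=s_1(\ell-1)\sigma/d .$$
B\'ezout's theorem for $(B,A)$ gives $\alpha\beta=dr_1r_2r_3$, that is, $s_1r_2r_3=\alpha\beta/e_0$. So by (\ref{degG})
$$N\deg G+\beta=\sigma\kappa_0,\qquad\kappa_0=\frac Nd\,s_1(\ell-1)(s_2m_3-s_1r_2)+\frac\beta{e_0}\in\Z .$$
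B\'ezout's theorem for $(P,G)$ reads $e\deg G=dm_1m_2m_3+\alpha\beta$, and it yields
$$e\kappa_0=Ns_1(\ell-1)m_2m_3+\ell\beta .$$
Now $dm_2=s_2e-dr_2$ and $e\equiv-N\alpha\pmod\ell$. So we can choose $N$ arbitrarily large with $\ell$ dividing $m_2$. Then $\ell$ does not divide $e$, and therefore it divides $\kappa_0$. The integer $\kappa=\kappa_0/\ell$ satisfies $\kappa(e+N\alpha)=N\deg G+\beta$, and it tends to infinity with $N$. Thus (iv) holds, and Proposition \ref{remove} gives a pair $(F,\Gamma)$ with support $\C$.

For the last assertion take $F'=\Gamma^m+HF$ from Lemma \ref{move}, with $m$ large. Consider the linear system spanned by $F'$ and by the forms $H'F$ of the same degree with $H'$ vanishing on $\C$. Its base locus is $\C$. A general member $X$ is smooth off $\C$ by Bertini's theorem, and it is smooth along $\C\cap\{y\neq0\}$ because its equation has a direction there. With $Y=V(F)$ we have $X\cap Y=V(F,\Gamma)=\C$. \QED

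Together with \cite{M}, the theorem shows that monomial curves in $\P^3$ are set-theoretic complete intersections over every algebraically closed field. Taking $a=1$ and $b=d-1$, we obtain the characteristic zero form of the theorem of \cite{H}.

\begin{Corollary}
For every $d\ge3$ the smooth rational curve $(s^d:s^{d-1}t:st^{d-1}:t^d)$ is a set-theoretic complete intersection on a normal surface with at most two singular points. In particular, in characteristic zero the degree of a smooth set-theoretic complete intersection is not bounded in terms of its genus, and such a curve need not be linearly normal.
\end{Corollary}

\begin{Remark}
In the language of \cite[7.1]{HP}, the class of $\C$ is a torsion element of ${\rm APic}\,X/\Z H$, where $H$ is the hyperplane class. The corollary shows that the genus bounds of \cite[7.9, 7.10]{HP} fail once two arbitrary isolated singular points are allowed. By the results of \cite{HP2}, it also follows that $H^2_I(k[x,y,z,w])$ has codepth two and is quasi-cyclic when $I$ is the ideal of a monomial curve.
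\end{Remark}

\begin{Remark}
The degrees of our surfaces are very large, and we have not tried to estimate them. Sections 4 and 5 depend on the torus action. Our argument does not decide whether an arbitrary connected curve in $\P^3$, or a monomial curve in $\P^n$ with $n\ge4$, is a set-theoretic complete intersection in characteristic zero.
\end{Remark}

\end{document}
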